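\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}
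\newcommand{\ini}{\operatorname{in}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[K-moduli in large characteristic]{A quantization proof of the K-moduli theorem in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K-semistable Fano varieties of given dimension and volume have a projective moduli space over $\ZZ[1/N]$, where $N$ depends only on these two numbers. In particular, in large characteristic they are bounded and lift to characteristic zero, and a K-semistable Fano variety over a number field has K-semistable reduction at all but finitely many primes. The proof carries K.~Zhang's quantization argument to positive characteristic, with the trace of Frobenius in the role of the $L^2$ norm. It needs neither resolution of singularities nor the minimal model program in positive characteristic.
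\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central task in algebraic geometry is to construct compact moduli spaces of varieties. For Fano varieties in characteristic zero this is accomplished by the K-moduli theorem, which says that the K-semistable ones with fixed dimension and volume form a stack of finite type with a projective moduli space. This theorem is the combined outcome of \cite{Jia20,LWX21,BX19,ABHX20,BLX22,Xu20,BHLX21,CP21,XZ20,LXZ22}; see \cite{Xu25,XZ26} for the state of the subject. The present article is about its extension to positive and mixed characteristic. Such an extension is needed for the arithmetic of Fano varieties, where integral models with K-semistable fibers are expected to minimize Odaka's modular height \cite{Oda18,HO22,AB24}.

One cannot obtain this extension just by spreading out the moduli space over $\QQ$. K-semistability, which is the inequality $\delta\geq1$ for the invariant of Fujita--Odaka \cite{FO18}, involves all the spaces $H^0(X,-mK_X)$, and each level $m$ has its own set of bad primes. Moreover, there could be K-semistable Fano varieties in characteristic $p$ that have no relation to characteristic zero.

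Our way around both difficulties comes from K.~Zhang's proof of the uniform Yau--Tian--Donaldson conjecture \cite{Zha24}. Its key idea is to bound the energy $E$ from above by the quantized energy $E_m$, up to a small relative error, at one level $m$ that works for all potentials. A question about all levels then becomes a question about a single finite dimensional space. We prove an estimate of this kind in characteristic $p$, at a level that depends neither on $p$ nor on the Cartier index of $K_X$, and deduce the following.

\begin{maintheorem}
For any $n$ and $V$ there is an integer $N>0$ such that K-semistable Fano varieties of dimension $n$ and volume $V$ form an algebraic stack of finite type over $\ZZ[1/N]$, with a moduli space that is projective over $\ZZ[1/N]$.
\end{maintheorem}

The stack contains \emph{all} K-semistable Fano varieties with these invariants in characteristic $p\nmid N$. Nothing is assumed about their liftability, Cartier index or Frobenius singularities. In positive characteristic the proof relies on two tools:
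\begin{itemize}
\item the trace of Frobenius, that is, the Cartier operator \cite[\S1.3]{BK05};
\item Okounkov bodies and concave transforms \cite{LM09,KK12,BC11,WN14}.
\end{itemize}
From characteristic zero, besides the K-moduli theorem itself, we take
\begin{itemize}
\item the K-polystable degeneration of Li--Wang--Xu \cite{LWX21};
\item its reduced uniform K-stability, proved by Liu--Xu--Zhuang \cite{LXZ22};
\item the existence of log canonical models \cite{BCHM}.
\end{itemize}

The closest earlier estimates are those of Blum--Jonsson \cite{BJ20} and Blum--Liu \cite{BL22}. They compare the expected vanishing order of a valuation with its level $m$ version by means of multiplier ideals, and in \cite{BL22} this gives the openness of uniform K-stability in characteristic zero. Their constants depend on a bounded family given in advance, and a comparison for valuations alone cannot decide the case $\delta=1$, where there is no room for an error. Our estimate applies to a class of norms that is closed under degeneration and under twisting by a torus, and this is what removes the error. Zhang's theorem itself has recently been extended to big classes on complex klt pairs \cite{DZ26}. In mixed characteristic, boundedness is known for stable surfaces \cite{HK19}. For Fano varieties of arbitrary dimension, as far as we know, it was open even whether one given K-semistable variety stays K-semistable modulo almost all primes.

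Several steps adapt known ideas. Producing adjoint sections with prescribed jets by the trace map goes back to Musta\c t\u a--Schwede \cite{MS14}. Initial degenerations and twists of filtrations are standard in characteristic zero \cite{BLZ22,Li22,XZ20}. The passage from birational boundedness to boundedness follows the pattern of Hacon--McKernan--Xu \cite{HMX13,HMX14}.

\textbf{Organization.} Section \ref{sec:setup} contains the definitions and the precise statements. Section \ref{sec:zero} prepares what we need from characteristic zero. In Section \ref{sec:quant} we work in characteristic $p$ and establish the key estimate, Proposition \ref{prop:key}. Theorems \ref{thm:main}, \ref{thm:bdd} and \ref{thm:open} are then proved in Section \ref{sec:proof}.

\section{Setup and the main results}\label{sec:setup}

\subsection{Notation and definitions}

A \emph{Fano variety} over an algebraically closed field $\Bbbk$ is a normal projective variety $X$ such that $-K_X$ is an ample $\QQ$-Cartier divisor. Put $n:=\dim X$, $V:=(-K_X)^n$ and
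$$
R_m=R_m(X):=H^0(X_{\rm reg},\omega^{-m}),\qquad d_m:=\dim R_m
$$
for every integer $m\geq0$, whether or not $mK_X$ is Cartier.

Let $F$ be a prime divisor \emph{over} $X$, so $F$ lies on a normal projective variety $Y$ with a birational morphism $\pi:Y\to X$. Its log discrepancy is $A(F):=1+\ord_F(K_Y-\pi^*K_X)$. For $0\neq s\in R_m$ let $\ord_F(s)\in\QQ_{\geq0}$ be the coefficient of $F$ in $\pi^*\dv_X(s)$, and set
$$
\chi_F(s):=\ord_F(s)-mA(F).
$$
We may also regard $s$ as a rational section of $\omega_Y^{-m}$, with divisor $\dv_Y(s)$. Then
\begin{equation}\label{eq:intrinsic}
\chi_F(s)=\operatorname{coeff}_F\dv_Y(s)-m.
\end{equation}
Following \cite{FO18,BJ20}, define
$$
S_m(F):=\max_{\{s_j\}}\frac1{md_m}\sum_j\ord_F(s_j),\qquad S(F):=\lim_{m\to\infty}S_m(F),\qquad \delta(X):=\inf_F\frac{A(F)}{S(F)},
$$
where $\{s_j\}$ runs through the bases of $R_m$. Thus $S(F)=\frac1V\int_0^\infty\vol(-\pi^*K_X-tF)\,dt$. Let $T(F)<\infty$ be the supremum of $\ord_F(s)/m$ over all $m\geq 1$ and $0\neq s\in R_m$. A \emph{divisorial valuation} is a multiple $c\ord_F$ with $c\in\QQ_{\geq0}$, so the trivial valuation is allowed. The invariants $A$, $S_m$ and $S$ extend by homogeneity.

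\begin{definition}
We call $X$ K-semistable if $\delta(X)\geq1$, and uniformly K-stable if $\delta(X)>1$.
\end{definition}

In characteristic zero this agrees with the definition by test configurations \cite{Fuj19,Li17,BJ20}. In positive characteristic we take it as the definition. A K-semistable Fano variety is klt, since $S(F)>0$. Over a general field all these terms refer to the base change to an algebraic closure.

A \emph{family of Fano varieties} is a flat proper morphism $\cX\to B$ of finite presentation whose geometric fibers are Fano varieties and which satisfies Koll\'ar's condition: every $\omega^{[j]}_{\cX/B}$ is flat over $B$ and commutes with base change. Let $\cM_{n,V}$ be the stack over $\ZZ$ of families whose fibers are K-semistable of dimension $n$ and volume $V$. It carries the CM $\QQ$-line bundle, the negative of the $(n+1)$-fold Deligne pairing of $-K_{\cX/B}$. We call $X$ \emph{K-polystable} if it is a closed point of $\cM_{n,V}\times\Spec\Bbbk$. In characteristic zero this is the usual notion \cite{LWX21}.

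Finally, the substitute for a good moduli space in positive characteristic is an \emph{adequate moduli space} \cite{Alp14}. For a quotient $[U/G]$ by a reductive group scheme, this is given by a $G$-invariant affine morphism $\varpi:U\to M$ with $\cO_M=(\varpi_*\cO_U)^G$.

\subsection{Main results}

\begin{theorem}[Main Theorem]\label{thm:main}
For any $n\geq1$ and $V>0$ there is an integer $N=N(n,V)>0$ such that, over $\ZZ[1/N]$,
\begin{enumerate}[\rm(i)]
\item $\cM_{n,V}$ is a flat algebraic stack of finite type;
\item it has an adequate moduli space $M_{n,V}$, whose geometric points correspond bijectively to isomorphism classes of K-polystable Fano varieties;
\item $M_{n,V}$ is projective, and a multiple of the CM line bundle descends to an ample line bundle on it.
\end{enumerate}
\end{theorem}

The two difficulties described in the introduction are resolved by the next two results. In characteristic zero the first is Jiang's theorem \cite{Jia20}.

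\begin{theorem}\label{thm:bdd}
For any $n\geq 1$ and $c>0$ there are positive integers $r$ and $p_0$ with the following property. If $X$ is a Fano variety of dimension $n$ in characteristic $p>p_0$ with $\delta(X)\geq c$ and $(-K_X)^n\geq c$, then $-rK_X$ is a very ample Cartier divisor.
\end{theorem}

\begin{theorem}\label{thm:open}
\begin{enumerate}[\rm(i)]
\item Let $\cX\to B$ be a family of Fano varieties, with $B$ of finite type over $\ZZ$. There are $N>0$ and an open set $U\subset B[1/N]$ such that a geometric point of $B[1/N]$ has K-semistable fiber if and only if it lies in $U$. The same holds for uniform K-stability.
\item Let $X$ be a klt Fano variety over a number field, with reductions $X_{\mathfrak p}$. Then $\delta(X_{\mathfrak p})\to\delta(X)$ as the residue characteristic tends to infinity. If $X$ is K-semistable, then so is $X_{\mathfrak p}$ for all but finitely many $\mathfrak p$.
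\end{enumerate}
\end{theorem}

We also obtain a lifting theorem and a semistable reduction theorem, with a set of excluded primes that does not depend on the variety.

\begin{corollary}\label{cor:lift}
Let $X$ be a K-semistable Fano variety of dimension $n$ and volume $V$, and let $p\nmid N(n,V)$ be a prime.
\begin{enumerate}[\rm(i)]
\item If the ground field is algebraically closed of characteristic $p$, then $X$ lifts to a family of K-semistable Fano varieties over a discrete valuation ring of characteristic zero.
\item If the ground field is the fraction field of a discrete valuation ring of residue characteristic $p$, then $X$ has a model with K-semistable special fiber over a discrete valuation ring dominating the given one in a finite field extension.
\end{enumerate}
\end{corollary}

\section{Input from characteristic zero}\label{sec:zero}

\subsection{Reduction modulo large primes}

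Ultraproducts give a convenient way to handle all large primes at once. Let $\Bbbk_i$ be algebraically closed fields of positive characteristics $p_i\to\infty$. Fix a non-principal ultrafilter $\cU$ on $\NN$, and say that a statement holds for \emph{almost all} $i$ if it holds on a set in $\cU$. The field $\KK:=\prod_i\Bbbk_i/\cU$ is algebraically closed of characteristic zero.

Any finite collection of varieties, morphisms, divisors, coherent sheaves and sections over $\KK$ is defined over a finitely generated ring $\Lambda\subset\KK$. This inclusion is induced by homomorphisms $\Lambda\to\Bbbk_i$, defined for almost all $i$. Base change gives the \emph{reductions} of our objects, which we mark with a subscript $i$. Any dense open subset of $\Spec\Lambda$ contains almost all of these points. So generic flatness and constructibility give the following.
\begin{itemize}
\item Integrality, normality, smoothness, birationality, simple normal crossings, very ampleness, linear equivalences and intersection numbers pass to almost all reductions.
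\item The cohomology of a coherent sheaf on a projective variety is the ultraproduct of the cohomologies of its reductions. In particular any sequence of sections is the reduction of a section.
\end{itemize}
Conversely, if $Z$ is of finite type over $\ZZ$, any sequence of points in $Z(\Bbbk_i)$ is the reduction of a point of $Z(\KK)$. Reduced equidimensional subschemes of bounded degree in a fixed projective space have finitely many Hilbert polynomials, independently of the field \cite[\S6]{Kle71}. Taking for $Z$ a Hilbert scheme, we see that any sequence of such subschemes is the reduction of one over $\KK$.

We will use an elementary inequality that holds in every characteristic \cite[Corollary 2.11]{Kol13}. If $Y$ is smooth and $y_1,\dots,y_h$ is part of a regular system of parameters at the center of a divisor $F$ over $Y$, then
\begin{equation}\label{eq:snc}
A_Y(F)\geq\ord_F(y_1)+\dots+\ord_F(y_h).
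\end{equation}

\begin{lemma}\label{lem:transfer}
Let $X$ be a Fano variety over $\KK$.
\begin{enumerate}[\rm(i)]
\item If $F$ is a prime divisor over $X$, then $A(F_i)=A(F)$ and $S(F_i)\geq S(F)$ for almost all $i$.
\item Let $s_1,\dots,s_d\in R_m(X)$ be nonzero. For almost all $i$ and every prime divisor $F$ over $X_i$, there is a divisorial valuation $w$ on $X$ with
$$
A(w)\leq A(F)\quad\text{and}\quad w(s_j)=\ord_F(s_{j,i})\text{ for all }j.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), spread out a resolution $\pi:Y\to X$ containing $F$ to a smooth family. The discrepancy is unchanged. By semicontinuity, none of the numbers $h^0(-k\pi^*K_X-lF)$, with $kK_X$ Cartier, can decrease under specialization.

For (ii), take a log resolution $\pi:Y\to X$ of $\sum_j\dv_X(s_j)$. Let $\sum_aD_a$ be the union of the total transform and the exceptional divisor. For almost all $i$ its reduction has simple normal crossings, with the same nonempty intersections, multiplicities and discrepancies. Put $c_a:=\ord_F(D_{a,i})\in\NN$. The $D_a$ with $c_a>0$ intersect, because their reductions contain the center of $F$. Let $w$ be the monomial valuation with weights $c_a$ along a component of this intersection. Then $w(D_a)=c_a$ for all $a$, so $w(s_j)=\ord_F(s_{j,i})$. Moreover,
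$$
A(F)=A_{Y_i}(F)+\sum_ac_a(A(D_a)-1)\geq\sum_ac_aA(D_a)=A(w)
$$
by \eqref{eq:snc}.
\end{proof}

\subsection{K-semistability at a single level}\label{sec:polystable}

Recall from \cite[Corollary 3.6]{BJ20} that on a klt Fano variety over $\KK$, for any $\varepsilon>0$,
\begin{equation}\label{eq:BJ}
S_m(v)\leq(1+\varepsilon)S(v)
\end{equation}
for all large $m$ with $mK_X$ Cartier and all valuations $v$ of finite log discrepancy.

Now let $X$ be K-semistable over $\KK$. By \cite[Theorem 1.3]{LWX21} it has a special test configuration $t:\cX\to\mathbb A^1$, possibly trivial, whose central fiber $\bar X$ is a K-polystable Fano variety. Fix $r$ such that $-rK_{\cX/\mathbb A^1}$ is Cartier and relatively very ample. In this subsection all degrees are multiples of $r$. Let $\TT\subset\operatorname{Aut}(\bar X)$ be a maximal torus through which $\Gm$ acts. The canonical action of $\TT$ gives weight decompositions $R_k(\bar X)=\bigoplus_u\bar R_{k,u}$. Below $\xi$ denotes a real linear form on the character lattice. The Futaki invariant of $\bar X$ vanishes, that is,
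\begin{equation}\label{eq:fut}
\lim_{k\to\infty}\frac1{kd_k}\sum_u\langle u,\xi\rangle\dim\bar R_{k,u}=0\quad\text{for all }\xi.
\end{equation}
A $\TT$-invariant divisorial valuation $v$ on $\bar X$ has \emph{twists} $v_\xi$ (see \cite{Li22} and \cite[Appendix A]{XZ20}). These are valuations of finite log discrepancy, possibly trivial, such that
\begin{equation}\label{eq:twist}
v_\xi(s)-kA(v_\xi)=v(s)-kA(v)+\langle u,\xi\rangle\quad\text{for }s\in\bar R_{k,u}.
\end{equation}
By \cite[Theorem 1.6]{LXZ22}, $\bar X$ is reduced uniformly K-stable. In the valuative form of \cite[Theorem 1.3]{Li22} and \cite[Appendix A]{XZ20}, this says that there is $\sigma\in(0,1)$ such that every such $v$ has a twist with
\begin{equation}\label{eq:reduced}
S(v_\xi)\leq(1-\sigma)A(v_\xi).
\end{equation}

A nonzero $s\in R_k(X)$ extends to a $\Gm$-invariant rational section $\tilde s$ of $-kK_{\cX/\mathbb A^1}$. Let $\ell(s)$ be the largest integer such that $t^{-\ell(s)}\tilde s$ is regular, and let $s^\flat\neq0$ be the restriction of this section to $\bar X$. Order the character lattice lexicographically. Let $\ini(s)$ be the component of $s^\flat$ of lowest weight, and $u(s)$ that weight. We have $H^1(\bar X,-kK_{\bar X})=0$. So, by the Rees construction, $\ini$ identifies the associated graded ring of the lexicographic valuation $(\ell,u)$ on $\bigoplus_{r|k}R_k(X)$ with $\bigoplus_{r|k}\bigoplus_u\bar R_{k,u}$.

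We write $x_+:=\max\{x,0\}$.

\begin{proposition}\label{prop:level}
The following holds for all large $m\in r\NN$. Let $s_1,\dots,s_{d_m}\in R_m(X)$ be such that the $\ini(s_j)$ form a basis of $R_m(\bar X)$, and let $w$ be a divisorial valuation on $X$. Then there are $\xi$ and $b\geq0$ such that
$$
\frac1{md_m}\sum_j\big(w(s_j)-mA(w)+\langle u(s_j),\xi\rangle+mb\big)_+\leq\Big(1-\frac\sigma2\Big)b.
$$
\end{proposition}

\begin{proof}
We first find a $\TT$-invariant divisorial valuation $v$ on $\bar X$ with
\begin{equation}\label{eq:v}
A(v)\leq A(w)\quad\text{and}\quad v(\ini(s_j))\geq w(s_j)\text{ for all }j.
\end{equation}
If all $w(s_j)$ vanish, the trivial valuation works. Otherwise choose an integer $d>0$ such that $e_j:=d/w(s_j)$ is an integer whenever $w(s_j)>0$. Summing over these $j$, set
$$
\mathfrak a:=\sum_j\cO_X(-e_j\dv s_j),\qquad\bar{\mathfrak a}:=\sum_j\cO_{\bar X}(-e_j\dv\ini(s_j)).
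$$
The family $\cX$ specializes each $s_j$ to $s_j^\flat$. A suitable one-parameter subgroup of $\TT$ then specializes each $s_j^\flat$ to $\ini(s_j)$. Applying the lower semicontinuity of log canonical thresholds twice gives
$$
\operatorname{lct}(\bar X,\bar{\mathfrak a})\leq\operatorname{lct}(X,\mathfrak a)\leq A(w)/d.
$$
The left side is computed by a divisor on a $\TT$-equivariant log resolution. Rescaling it so that $v(\bar{\mathfrak a})=d$, we get \eqref{eq:v}.

Choose $\xi$ as in \eqref{eq:reduced} and put $b:=A(v_\xi)$. By \eqref{eq:v} and \eqref{eq:twist}, the $j$-th summand in the statement is at most the nonnegative number $v_\xi(\ini(s_j))$. So the left side is at most $S_m(v_\xi)$, and we conclude by \eqref{eq:reduced} and by \eqref{eq:BJ} with $\varepsilon=\sigma/2$.
\end{proof}

\section{Quantization}\label{sec:quant}

In this section $X$ is a Fano variety over an algebraically closed field $\Bbbk$ of any characteristic $p>0$. Fix a smooth closed point $x\in X$ and a number $\rho\geq1$ such that
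\begin{equation}\label{eq:rho}
V\geq1/\rho\quad\text{and}\quad\mult_x(s)\leq\rho k\text{ for all $k$ and all }0\neq s\in R_k.
\end{equation}
The letter $C$ denotes constants that depend only on $n$ and $\rho$.

\subsection{Okounkov bodies and norms}

Choose local coordinates $z_1,\dots,z_n$ at $x$, and put $\theta:=z_1\partial_{z_1}\wedge\dots\wedge z_n\partial_{z_n}$. Every $s\in R_k$ has a formal expansion
\begin{equation}\label{eq:expand}
s=\Big(\sum_{a\in\ZZ^n}c_az^a\Big)\theta^k,
\end{equation}
in which all exponents satisfy $a_j\geq-k$. Order $\ZZ^n$ first by the sum of the coordinates and then lexicographically. Let $\nu(s)$ be the least $a$ with $c_a\neq0$. Put $\Gamma_k:=\nu(R_k\setminus0)$, and let $\Delta$ be the closed convex hull of $\bigcup_{k\geq1}\Gamma_k/k$, with interior $\Delta^\circ$. Since $\sum_j(\nu_j(s)+k)=\mult_x(s)$, we have $\Delta\subset[-\rho,\rho]^n$.

For all large $k$ the space $R_k$ generates the $1$-jets at $x$, so the pairs $(k,a)$ with $a\in\Gamma_k$ generate the group $\ZZ^{n+1}$. The following facts are therefore provided by \cite{LM09,KK12}. Any subspace $W\subset R_k$ has $\#\nu(W\setminus0)=\dim W$. One has $\vol\Delta=V/n!$. For any compact $\Omega\subset\Delta^\circ$,
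\begin{equation}\label{eq:Khov}
k\Omega\cap\ZZ^n\subset\Gamma_k\quad\text{for all large }k.
\end{equation}
Counting the unit cubes that meet the boundary of a convex set, we also have
\begin{equation}\label{eq:count}
\big|\#(lP\cap\ZZ^n)-l^n\vol P\big|\leq Cl^{n-1}\quad\text{for all convex }P\subset\Delta\text{ and all }l\geq1.
\end{equation}

Fix an integer $r\geq1$ prime to $p$; the case $r=1$ is allowed. A \emph{graded norm} on $\bigoplus_{r|k}R_k$ is a collection of functions $\chi:R_k\setminus0\to\RR$, invariant under $\Bbbk^*$ and of size $O(k)$, such that
$$
\chi(s+s')\geq\min\{\chi(s),\chi(s')\},\qquad\chi(ss')\geq\chi(s)+\chi(s'),
$$
with the convention $\chi(0)=+\infty$. Its \emph{jumping numbers} $\lambda_{k,1},\dots,\lambda_{k,d_k}$ are its values on a basis adapted to the subspaces $\{\chi\geq\lambda\}\subset R_k$. Counted with multiplicity, they are also the numbers
$$
\chi_k[a]:=\max\{\chi(s):s\in R_k,\ \nu(s)=a\},\qquad a\in\Gamma_k.
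$$
The quantized energy and the energy of $\chi$ are
$$
E_k(\chi):=\frac1{kd_k}\sum_j\lambda_{k,j},\qquad E(\chi):=\lim_{k\to\infty}E_k(\chi).
$$
For instance, $\ord_F$ and $\chi_F$ are graded norms, and $E(\chi_F)=S(F)-A(F)$.

By \cite{BC11} and \cite[Theorem 3.1]{WN14}, there is a bounded concave function $G$ on $\Delta^\circ$, the \emph{concave transform} of $\chi$, such that
\begin{equation}\label{eq:G}
\chi_k[a_k]/k\to G(y)\quad\text{whenever }a_k\in\Gamma_k,\ k\to\infty,\ a_k/k\to y\in\Delta^\circ.
\end{equation}
The distribution of the numbers $\lambda_{k,j}/k$ converges to that of $G$, so $E(\chi)$ is the mean value of $G$ on $\Delta$. By superadditivity, $\chi_k[a]\leq kG(a/k)$ for $a\in\Gamma_k\cap k\Delta^\circ$. These are results about superadditive functions on semigroups, so the characteristic plays no role in them.

The next lemma is well known in characteristic zero, and its usual proof applies here.

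\begin{lemma}\label{lem:dist}
Let $G_F$ be the concave transform of $\ord_F$. Then $S(F)\geq T(F)/(n+1)>0$, and
$$
\vol\{G_F<\tau T(F)\}\geq\tau^n\vol\Delta\quad\text{for }0<\tau\leq1.
$$
\end{lemma}

\begin{proof}
Let $\Delta'$ be the Okounkov body of $-\pi^*K_X$ for a flag on $Y$ that begins with $F$. The first coordinate $y_1$ on $\Delta'$ has the same distribution as $G_F$, since both are the limit distribution of the normalized jumping numbers of $\ord_F$. As $-K_X$ is semiample, the range of $y_1$ is $[0,T(F)]$, and $T(F)>0$ because $\Delta'$ has interior points. Contracting $\Delta'$ by the factor $\tau$ toward a point with $y_1=0$ gives the second assertion. Contracting toward a point with $y_1=T(F)$ gives $\vol\{y_1\geq\tau T(F)\}\geq(1-\tau)^n\vol\Delta'$, and integration in $\tau$ gives the first.
\end{proof}

\subsection{The trace map}

Let $q=p^e$ with $q\equiv1\bmod r$. For $m\in r\NN$ put $k:=q(m+1)-1\in r\NN$. A rational section of $\omega^{-k}$ can be written as $\eta\otimes h^q$, where $\eta$ is a rational $n$-form and $h$ is a rational section of $\omega^{-(m+1)}$. Applying the $e$-th iterate of the Cartier operator to $\eta$ and replacing $h^q$ by $h$, we get a rational section of $\omega^{-m}$. This defines an additive map $\Tr_q$ that depends only on the function field (see \cite[\S1.3]{BK05}). At any smooth point of any birational model where $s$ has a Laurent expansion \eqref{eq:expand}, it is given by
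\begin{equation}\label{eq:trace}
\Tr_q(s)=\Big(\sum_ac_{qa}^{1/q}z^a\Big)\theta^m.
\end{equation}
Since $qa_j\geq-k$ forces $a_j\geq-m$, it maps $R_k$ to $R_m$.

\begin{definition}
A graded norm $\chi$ is \emph{compatible} if $\chi(\Tr_qs)\geq\chi(s)/q$ for all $q$ and $m$ as above and all $s\in R_{q(m+1)-1}$.
\end{definition}

\begin{lemma}\label{lem:compatible}
The norm $\chi_F$ is compatible for every prime divisor $F$ over $X$.
\end{lemma}

\begin{proof}
Expand $s$ at a general point of $F\subset Y$, in coordinates with $F=\{z_1=0\}$. By \eqref{eq:intrinsic}, $\chi_F(s)$ is the least $a_1$ with $c_a\neq0$. Now apply \eqref{eq:trace}.
\end{proof}

The trace carries information from arbitrarily high levels down to a fixed one.

\begin{lemma}\label{lem:lattice}
Let $m\in r\NN$ and $a\in(m+1)\Delta^\circ\cap\ZZ^n$. Then $a\in\Gamma_m$, and every compatible norm $\chi$, with concave transform $G$, satisfies
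$$
\chi_m[a]\geq(m+1)\,G\Big(\frac a{m+1}\Big).
$$
\end{lemma}

\begin{proof}
Let $q\to\infty$ and $k=q(m+1)-1$. Then $qa/k\to a/(m+1)\in\Delta^\circ$, so $qa\in\Gamma_k$ for large $q$ by \eqref{eq:Khov}. Pick $s\in R_k$ with $\nu(s)=qa$. By \eqref{eq:trace}, $\Tr_qs\neq0$ and $\nu(\Tr_qs)=a$. If we choose $s$ with $\chi(s)=\chi_k[qa]$, then compatibility gives $\chi_m[a]\geq\chi_k[qa]/q$. It remains to use \eqref{eq:G}.
\end{proof}

Taking $r=1$ we get $(m+1)\Delta^\circ\cap\ZZ^n\subset\Gamma_m\subset m\Delta$ for all $m\geq 1$. So by \eqref{eq:count},
\begin{equation}\label{eq:dm}
|d_m-m^n\vol\Delta|\leq Cm^{n-1}.
\end{equation}

\subsection{Comparing $E$ with $E_m$}

We come to the counterpart of the key estimate of \cite[\S4.3]{Zha24}. For $b\geq0$ put
$$
E_m(\chi;b):=\frac1{md_m}\sum_j(\lambda_{m,j}+mb)_+.
$$
This equals $E_m(\chi)+b$ when $\chi\geq-mb$ on $R_m$.

\begin{proposition}\label{prop:key}
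For any $\varepsilon\in(0,1)$ there is $m_0=m_0(n,\rho,\varepsilon)$ such that
$$
E(\chi)\leq(1+\varepsilon)E_m(\chi;b)-(1-\varepsilon)b
$$
for all $m\geq m_0$ in $r\NN$, all compatible norms $\chi$ and all $b\geq0$.
\end{proposition}

\begin{proof}
Put $g:=G+\frac m{m+1}b$, and let $\bar g=E(\chi)+\frac m{m+1}b$ be its mean value. It suffices to show that $\bar g\leq(1+\varepsilon)E_m(\chi;b)$. We may assume $\bar g>0$, so that $h:=\sup g>0$.

We first control $h$. The nonnegative function $h-g$ has mean value less than $h$, so the set $\{g>-h\}$ has volume at least $\frac12\vol\Delta$. Contract this set by the factor $1/8$ toward a point where $g>3h/4$. By concavity, $g>h/2$ on its image. Since $\vol\Delta\geq1/(n!\rho)$, it follows that
$$
h\leq C\int_\Delta g_+.
$$
The sets $\{g>\tau\}\subset\Delta^\circ$ are convex. Hence Lemma \ref{lem:lattice} and \eqref{eq:count} give
\begin{align*}
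md_mE_m(\chi;b)&\geq(m+1)\sum_{a\in(m+1)\Delta^\circ\cap\ZZ^n}g_+\Big(\frac a{m+1}\Big)\\
&=(m+1)\int_0^h\#\big((m+1)\{g>\tau\}\cap\ZZ^n\big)\,d\tau\\
&\geq(m+1)^{n+1}\Big(\int_\Delta g_+-\frac{Ch}m\Big)\geq(m+1)^{n+1}\Big(1-\frac Cm\Big)\int_\Delta g_+.
\end{align*}
As $\int_\Delta g_+\geq\bar g\vol\Delta$, the assertion follows from \eqref{eq:dm}.
\end{proof}

If $A(F)\geq0$, we can take $\chi=\chi_F$ and $b=A(F)$. This yields
\begin{equation}\label{eq:SSm}
S(F)\leq(1+\varepsilon)S_m(F)+\varepsilon A(F)\quad\text{for }m\geq m_0.
\end{equation}

\subsection{The linear system at a fixed level}

The same lemma controls $|-mK_X|$ without any bound on the Cartier index.

\begin{proposition}\label{prop:bir}
Let $0<c\leq1$, and assume that $\delta(X)\geq c$ and $V\geq c$. Then \eqref{eq:rho} holds with $\rho=n(n+1)/c$, so $V$ is bounded above in terms of $n$ and $c$. Moreover, there is $m=m(n,c)\geq2$ such that
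\begin{enumerate}[\rm(i)]
\item $R_m$ defines a birational map from $X$ onto its image;
\item for every prime divisor $F$ over $X$, some nonzero $s\in R_m$ has $\ord_F(s)<\frac m2A(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dist}, $A(F)\geq\alpha T(F)$ for all $F$, where $\alpha:=c/(n+1)$. Applying this to the blow-up of $x$ gives \eqref{eq:rho}, and then $V\leq n!(2\rho)^n$.

(i) The body $\Delta$ has bounded diameter and its volume is bounded below, so it contains a ball of radius $1/C$. Let $\Delta_1$ be the contraction of $\Delta$ by the factor $(2/3)^{1/n}$ toward the center of this ball. For $m\geq C$, every unit lattice cube that meets $(m+1)\Delta_1$ lies in $(m+1)\Delta^\circ$, so its vertices are in $\Gamma_m$. Thus the differences of elements of $\Gamma_m$ generate $\ZZ^n$, and the convex hull of $\Gamma_m$ has volume at least $\frac23m^nV/n!$.

Let $Y'$ be the closure of the image of the map $\phi$ defined by $R_m$. Its Hilbert function in degree $j$ is at least the cardinality of the $j$-fold sum $\Gamma_m+\dots+\Gamma_m$. This cardinality is asymptotic to $j^n$ times the volume of the convex hull \cite{KK12}. So $\dim Y'=n$ and $\deg Y'\geq\frac23m^nV$. On the normalized graph of $\phi$, the sections of $\phi^*\cO(j)$ inject into $R_{jm}$, whence
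\begin{equation}\label{eq:deg}
\deg\phi\cdot\deg Y'\leq m^nV.
\end{equation}
Here $\deg\phi$ is the degree of the extension of function fields. It must therefore be $1$.

(ii) Suppose that $\ord_F\geq\frac m2A(F)$ on $R_m$. Then every point of $\Gamma_m/m$ lies on the boundary of $\Delta$ or in the convex set $\{G_F\geq\frac\alpha2T(F)\}$. By Lemma \ref{lem:dist} and \eqref{eq:count},
$$
d_m\leq\big(1-(\alpha/2)^n\big)m^n\vol\Delta+Cm^{n-1}.
$$
This contradicts \eqref{eq:dm} once $m$ is large in terms of $n$ and $c$.
\end{proof}

\section{Proving the K-moduli theorem}\label{sec:proof}

We return to the notation of Section \ref{sec:zero}. We first compare one variety over $\KK$ with its reductions.

\begin{theorem}\label{thm:Los}
Let $X$ be a Fano variety over $\KK$. Then $X$ is K-semistable (resp.\ uniformly K-stable) if and only if almost all $X_i$ are. If $X$ is klt, then $\lim_\cU\delta(X_i)=\delta(X)$.
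\end{theorem}

\begin{proof}
If $-rK_X$ is very ample, then almost all $X_i$ satisfy \eqref{eq:rho} with $\rho=\max\{1,1/V,r^{n-1}V\}$, because the multiplicity of a divisor at a point is at most its degree. So Proposition \ref{prop:key} applies to them with $m_0$ independent of $i$. We proceed in three steps.

\textbf{Step 1: convergence of $\delta$.}

Assume that $X$ is klt, so $\delta(X)>0$ by \cite{BJ20}. Lemma \ref{lem:transfer}(i) gives $\lim_\cU\delta(X_i)\leq\delta(X)$. For the other direction fix $\varepsilon$, and then $m$ for which \eqref{eq:BJ} holds on $X$ and \eqref{eq:SSm} holds on almost all $X_i$. For each $i$ take any prime divisor $F^i$ over $X_i$, and a basis of $R_m(X_i)$ that computes $S_m(F^i)$. These bases are the reductions of a basis of $R_m(X)$. For almost all $i$, Lemma \ref{lem:transfer}(ii) provides $w$, depending on $i$, with $0\leq A(w)\leq A(F^i)$ and
$$
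S_m(F^i)\leq S_m(w)\leq(1+\varepsilon)S(w)\leq(1+\varepsilon)A(F^i)/\delta(X).
$$
By \eqref{eq:SSm}, $S(F^i)\leq\big((1+\varepsilon)^2/\delta(X)+\varepsilon\big)A(F^i)$. Since the $F^i$ and $\varepsilon$ are arbitrary, $\lim_\cU\delta(X_i)\geq\delta(X)$.

In particular, $\delta(X)>1$ implies $\delta(X_i)>1$ for almost all $i$. If $\delta(X)<1$, with $X$ klt or not, some $F$ has $A(F)<S(F)$. If $\delta(X)=1$, some $F$ has $A(F)=S(F)$ by \cite[Theorem 1.2]{LXZ22}. In these two cases Lemma \ref{lem:transfer}(i) gives $\delta(X_i)<1$ and $\delta(X_i)\leq1$ respectively. It remains to show that almost all $X_i$ are K-semistable when $X$ is, which we assume from now on.

\textbf{Step 2: degenerating and twisting a compatible norm.}

Take $\cX$, $\bar X$, $\TT$, $r$ and $\sigma$ from Section \ref{sec:polystable}. After spreading out and shrinking the base, the higher cohomology of $-kK_{\bar X}$ vanishes on all fibers for all positive $k\in r\NN$. Indeed, Serre vanishing handles all large $k$, and Kawamata--Viehweg vanishing with semicontinuity handles the finitely many others. So for almost all $i$ we have $p_i\nmid r$, the weight spaces of $R_k(\bar X_i)$ have the same dimensions as those of $R_k(\bar X)$ for all $k\in r\NN$, and the construction of $\ini$ applies to $\cX_i$. Fix such an $i$.

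We claim that for $s\in R_{q(m+1)-1}(X_i)$,
\begin{equation}\label{eq:commute}
\Tr_q(\ini(s))\neq0\quad\Longrightarrow\quad\Tr_qs\neq0\ \text{ and }\ \ini(\Tr_qs)=\Tr_q(\ini(s)).
\end{equation}
The trace commutes with automorphisms and takes $q$-th roots of scalars. So on $\bar X_i$ it sends a vector of weight $u$ to a vector of weight $u/q$, and kills it if $u$ is not divisible by $q$. Hence $\Tr_q(\ini(s))$ is the lowest weight component of $\Tr_q(s^\flat)$. Also $q$ divides $\ell(s)$, which up to sign is the $\Gm$-weight of $s^\flat$.

Now put $k=q(m+1)-1$, and view $\hat s:=\tilde s\otimes(t\partial_t)^k$ as a rational section of $\omega_{\cX_i}^{-k}$. Formula \eqref{eq:trace} in product coordinates on $X_i\times\Gm$ shows that $\Tr_q\hat s=\widehat{\Tr_qs}$. In coordinates $(t,z)$ at a smooth point of $\bar X_i$, write
$$
\hat s=\Big(\sum_{l\geq\ell(s)}\sum_ac_{l,a}t^lz^a\Big)(t\partial_t\wedge\theta)^k,\quad\text{so that}\quad s^\flat=\Big(\sum_ac_{\ell(s),a}z^a\Big)\theta^k.
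$$
By \eqref{eq:trace} again, $\Tr_q\hat s$ involves only powers $t^l$ with $l\geq\ell(s)/q$, and the coefficient of $t^{\ell(s)/q}$ is $\Tr_q(s^\flat)\neq0$. Thus $(\Tr_qs)^\flat=\Tr_q(s^\flat)$, which proves \eqref{eq:commute}.

Let $\chi$ be a compatible norm on $\bigoplus_{r|k}R_k(X_i)$. For a nonzero weight vector $\bar s$ on $\bar X_i$ put
$$
\bar\chi(\bar s):=\max\{\chi(s):\ini(s)=\bar s\}.
$$
For any $\xi$, and for a sum of vectors $\bar s_u$ of distinct weights $u$, put
$$
\bar\chi_\xi\Big(\sum_u\bar s_u\Big):=\min_u\big(\bar\chi(\bar s_u)+\langle u,\xi\rangle\big).
$$
This is a graded norm, since $\ini$ is multiplicative. It is compatible: on weight vectors this follows from \eqref{eq:commute} and the fact that the trace divides weights by $q$, and in general it follows by additivity. Passing to an associated graded space preserves jumping numbers, so $E(\bar\chi_0)=E(\chi)$. Then \eqref{eq:fut} gives
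\begin{equation}\label{eq:sameE}
E(\bar\chi_\xi)=E(\chi)\quad\text{for all }\xi.
\end{equation}

\textbf{Step 3: K-semistability of $X_i$.}

Fix $\varepsilon$ with $(1+\varepsilon)(1-\sigma/2)\leq1-\varepsilon$. Fix $m\in r\NN$ for which Proposition \ref{prop:level} holds, and for which Proposition \ref{prop:key} holds on almost all $\bar X_i$. Suppose that for almost all $i$ there is $F^i$ over $X_i$ with $S(F^i)>A(F^i)$.

By Lemma \ref{lem:compatible} we can apply Step 2 to $\chi=\chi_{F^i}$. Choose a basis adapted to $\bar\chi$ in each weight space of $R_m(\bar X_i)$. Write the resulting basis of $R_m(\bar X_i)$ as $\ini(s_{j,i})$, where the lifts satisfy $\chi(s_{j,i})=\bar\chi(\ini(s_{j,i}))$. The $s_{j,i}$ are the reductions of sections $s_j\in R_m(X)$. On the single space $R_m$, the map $\ini$ is described by a finite flag and by linear isomorphisms on its graded pieces, so it commutes with reduction. Hence the $\ini(s_j)$ form a basis of $R_m(\bar X)$, and $u(s_{j,i})=u(s_j)$ for almost all $i$.

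Fix one $i$ for which all of this holds and for which Lemma \ref{lem:transfer}(ii) applies to the $s_j$. Let $w$ be the valuation that the lemma attaches to $F^i$, and take $\xi$ and $b$ from Proposition \ref{prop:level}. The jumping numbers of $\bar\chi_\xi$ at level $m$ are
$$
\chi_{F^i}(s_{j,i})+\langle u(s_j),\xi\rangle\leq w(s_j)-mA(w)+\langle u(s_j),\xi\rangle.
$$
Thus $E_m(\bar\chi_\xi;b)\leq(1-\sigma/2)b$. By \eqref{eq:sameE} and Proposition \ref{prop:key},
$$
0<S(F^i)-A(F^i)=E(\bar\chi_\xi)\leq\big((1+\varepsilon)(1-\sigma/2)-(1-\varepsilon)\big)b\leq0,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
The K-semistable locus of $B_\QQ$ is open by \cite{BLX22,Xu20}. Extend it to an open set $U\subset B$. If (i) failed, there would be geometric points $b_i\in B(\Bbbk_i)$, with $p_i\to\infty$, at which the equivalence fails. They define a point $b\in B(\KK)$, which lies in $U$ if and only if almost all $b_i$ do. This contradicts Theorem \ref{thm:Los} for the fiber over $b$. The uniformly K-stable case is the same, using \cite{BL22}.

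For (ii), apply Theorem \ref{thm:Los} to the algebraic closures of the residue fields along any sequence of distinct primes. Here we use that in characteristic zero $\delta$ is unchanged by extensions of algebraically closed fields \cite{CP21}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
We may assume $c\leq1$. If the theorem fails, there are Fano varieties $X_i$ over fields $\Bbbk_i$ of characteristic $p_i>i$ which satisfy the hypotheses, but for which $-i!K_{X_i}$ is not a very ample Cartier divisor. We get a contradiction by finding one $r$ such that $-rK_{X_i}$ is very ample for almost all $i$. Note that the $X_i$ are not yet known to be the reductions of a variety over $\KK$. Take $m$ from Proposition \ref{prop:bir}, and recall that the volumes $V_i$ are bounded above.

\textbf{Step 1: a common birational model.}

Let $s_{0,i},s_{1,i},\dots$ be a basis of $R_m(X_i)$. By \eqref{eq:dm} its length is the same for almost all $i$. The functions $x_{j,i}:=s_{j,i}/s_{0,i}$ generate the function field, so after renumbering $\eta_i:=dx_{1,i}\wedge\dots\wedge dx_{n,i}\neq0$. The Wronskian identity
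\begin{equation}\label{eq:wronski}
f_0^{n+1}\,d\Big(\frac{f_1}{f_0}\Big)\wedge\dots\wedge d\Big(\frac{f_n}{f_0}\Big)=\sum_{j=0}^n(-1)^jf_j\,df_0\wedge\dots\wedge\widehat{df_j}\wedge\dots\wedge df_n
\end{equation}
shows that $s_{0,i}^{n+1}\eta_i\in R_{(n+1)m-1}(X_i)$. Put $l:=m((n+1)m-1)$. Then the rational function
$$
\varphi_i:=s_{0,i}\,\eta_i^m=(s_{0,i}^{n+1}\eta_i)^m\big/s_{0,i}^{(n+1)m-1}
$$
is a quotient of two elements of $R_l(X_i)$, and so is each $x_{j,i}$.

Let $Y_i'$ be the birational image of $X_i$ under $R_l(X_i)$. By \eqref{eq:dm} and \eqref{eq:deg} at level $l$, its degree and the dimension of its ambient space are bounded. So the $Y_i'$ are the reductions of a variety $Y'$ over $\KK$. Being quotients of linear forms, $\varphi_i$ and $x_{j,i}$ are the reductions of rational functions on $Y'$. Hence the $s_{j,i}=\varphi_ix_{j,i}\eta_i^{-m}$ are the reductions of rational sections $s_j$ of $\omega^{-m}$ on $Y'$.

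Choose a projective resolution $Y\to Y'$ on which $\Phi:=\min_j\dv_Y(s_j)$ has simple normal crossing support, and the divisors $\dv_Y(s_j)-\Phi$ span a base point free system. A member $Q$ of this system is big, and $-mK_Y\sim Q+\Phi$. Write $B:=\Phi/m=B^+-B^-$, with $B^\pm$ effective and without common components. On any higher model, the divisor defined in the same way is the crepant pullback of $B$. The same is true after reduction. So by \eqref{eq:intrinsic}, for almost all $i$ and every divisor $F$ over $X_i$,
\begin{equation}\label{eq:crepant}
A_{(Y_i,B_i)}(F)=-\frac1m\min_j\chi_F(s_{j,i})=A(F)-\frac1m\min_j\ord_F(s_{j,i}).
\end{equation}
This is positive by Proposition \ref{prop:bir}(ii), so the coefficients of $B$ are less than $1$. After further blow-ups we may assume that the components of $B^+$ are disjoint \cite[Proposition 2.36]{KM98}.

Then $A_{(Y_i,B_i)}(F)>1$ for every $F$ that is exceptional over $Y_i$. Indeed, its center has codimension at least two and lies on at most one component of $B_i^+$. So \eqref{eq:snc} bounds this log discrepancy from below by $(1-\beta)\ord_F(y_1)+\ord_F(y_2)$, for two parameters $y_1,y_2$ and some $\beta<1$. On the other hand, \eqref{eq:crepant} is at most $1$ if $F$ is a divisor on $X_i$. Therefore every prime divisor on $X_i$ appears on $Y_i$; that is, the birational map $\psi_i:Y_i\dashrightarrow X_i$ is a contraction.

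\textbf{Step 2: the contracted divisors are bounded.}

Let $\Sigma_i$ be the sum of the prime divisors contracted by $\psi_i$. The divisor $\psi_{i*}\Phi_i$ is effective, and $\psi_{i*}(Q_i+\Phi_i)\sim-mK_{X_i}$. Hence
\begin{equation}\label{eq:volbd}
\vol(aQ_i+\Sigma_i)\leq(am)^nV_i\quad\text{for all }a\in\NN.
\end{equation}
Fix a very ample $H$ on $Y$ such that $K_Y+nH$ is base point free and $H^1(Y,K_Y+nH)=0$. We claim that, for almost all $i$, the linear system of $L_i:=K_{Y_i}+nH_i+\Sigma_i$ has no fixed component.

Only a component $F$ of $\Sigma_i$ could be fixed. Apply \eqref{eq:wronski}, in dimension $n-1$, to $n$ general sections of $H_i$. We get a section of $\Omega^{n-1}_{Y_i}(nH_i)$ whose pullback to $F$ is generically nonzero. Its wedge product with $df/f$, where $f$ is a local equation of $F$, is a well defined nonzero section of $\omega_{Y_i}(nH_i+F)|_F$. It lifts to $Y_i$ by the vanishing of $H^1$. So $F$ is not fixed, as claimed.

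Let $\mu$ be the normalized blow-up of the base ideal of $|L_i|$, and $L_i'$ the free part of $\mu^*L_i$. By the claim, $\mu_*L_i'\sim L_i$. Since $L_i'$ and $\mu^*H_i$ are nef,
$$
\Sigma_i\cdot H_i^{n-1}\leq L_i\cdot H_i^{n-1}\leq(L_i'+\mu^*H_i)^n\leq\vol(L_i+H_i).
$$
As $Q$ is big, $aQ-K_Y-(n+1)H$ has a nonzero section for some $a$. So the right side is bounded by \eqref{eq:volbd}. It follows that the $\Sigma_i$ are the reductions of a reduced divisor $\Sigma$ on $Y$.

\textbf{Step 3: recovering $X_i$.}

Take $Q=\dv_Y(s)-\Phi$ for a general linear combination $s$ of the $s_j$. Then $Q$ has no component in $\Sigma$, and $(Y,B^++\frac1mQ)$ is klt. Let $D\geq Q$ be obtained from $\dv_Y(s)$ by deleting the components in $\Sigma$. Thus $D_i$ is the strict transform of $\dv_{X_i}(s_i)$. Note that $B^-$ is supported on $\Sigma$.

For a component $F$ of $\Sigma_i$ we have $\ord_F(s_i)=\min_j\ord_F(s_{j,i})<\frac m2A(F)$. So by \eqref{eq:crepant},
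$$
\ord_F(s_i)<mA(F)-\ord_F(s_i)=m-\operatorname{coeff}_F\Phi_i\leq e
$$
for a positive integer $e$ that is independent of $i$ and $F$. For $s'\in R_{jm}(X_i)$, the function $s'/s_i^j$ therefore has poles of order at most $je$ along $\Sigma_i$. Consequently, for any effective integral divisor $\Sigma'$ supported on $\Sigma_i$,
\begin{equation}\label{eq:ring}
H^0\big(Y_i,j(D_i+e\Sigma_i+\Sigma')\big)=s_i^{-j}R_{jm}(X_i)\quad\text{for all }j\geq0.
\end{equation}
Here the inclusion from left to right holds because $\psi_i$ is a contraction.

Choose a large multiple $\kappa$ of $m$ such that $(Y,\Theta)$ is klt, where $\Theta:=B^++\frac1mQ+\frac1\kappa(D+e\Sigma)$. Then
$$
\kappa(K_Y+\Theta)\sim_\QQ D^*:=D+e\Sigma+\kappa B^-,
$$
which is big. By \cite[Theorem 1.2]{BCHM}, $(Y,\Theta)$ has a log canonical model $Z$. Thus $Z$ is a normal projective variety, and on a common resolution $Y\xleftarrow{f}W\xrightarrow{g}Z$ we have
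$$
d\,f^*D^*\sim g^*H_Z+\Xi,
$$
with $d$ a positive integer, $H_Z$ very ample, and $\Xi$ effective and $g$-exceptional. All of this persists for almost all $i$. With \eqref{eq:ring} it gives
$$
\bigoplus_jR_{jdm}(X_i)\cong\bigoplus_jH^0(Z_i,jH_{Z,i}),
$$
compatibly with the identification of the function fields. Taking Proj, the birational map $X_i\dashrightarrow Z_i$ is an isomorphism. Pushing the linear equivalence forward to $Z_i$, we find that $-dmK_{X_i}\sim H_{Z,i}$ is very ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work over $\ZZ[1/N]$, and enlarge $N$ finitely many times. By Theorem \ref{thm:bdd} and \cite{Jia20}, there is $r$ such that $-rK_X$ is very ample for every geometric point $X$ of $\cM_{n,V}$. These embeddings have degree $r^nV$, and hence $d_r\leq r^nV+n$. So only finitely many Hilbert polynomials occur. After replacing $r$ by a multiple, the higher cohomology of $-rK_X$ vanishes as well. The Hilbert polynomial is locally constant in families, so we may treat one polynomial at a time.

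Consider subschemes of $\mathbb P^{d_r-1}$ with this Hilbert polynomial that are geometrically normal and integral, and are embedded by a complete linear system without higher cohomology. They form an open subscheme of the Hilbert scheme. Impose Koll\'ar's condition for $-r\leq j<0$, and require that $\omega^{[-r]}\cong\cO(1)$ locally on the base. Koll\'ar's condition for all $j$ then follows. By the flattening decomposition for hulls \cite[Chapter 9]{Kol23} and the seesaw theorem, these conditions are represented by a scheme $Z$ of finite type, on which $G:=\mathrm{PGL}_{d_r}$ acts. By Theorem \ref{thm:open}(i) its K-semistable locus is an open subscheme $U$. The corresponding part of $\cM_{n,V}$ is $[U/G]$, and by generic flatness we may assume that $U$ is flat. This proves (i).

The K-moduli theorem in characteristic zero (see \cite[Theorem 1.3]{LXZ22} and \cite{Xu25}) provides a projective good moduli space of $[U_{\bar\QQ}/G]$, on which a multiple of the CM line bundle descends to an ample line bundle. By Galois descent it is defined over $\QQ$. Spreading out, we get a $G$-invariant affine morphism $\varpi:U\to M$ to a projective scheme over $\ZZ[1/N]$, and an ample line bundle on $M$ that pulls back equivariantly to a multiple of the CM line bundle.

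By Seshadri's theorem \cite{Ses77}, $(\varpi_*\cO_U)^G$ is an $\cO_M$-algebra of finite type. Its formation commutes with flat base change, so $\cO_M\to(\varpi_*\cO_U)^G$ is an isomorphism over $\QQ$. It is therefore an isomorphism after enlarging $N$, and $M$ is an adequate moduli space. Its geometric points correspond to closed orbits \cite[Theorem 5.3.1]{Alp14}. This proves (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lift}]
The scheme $U$ is flat and of finite type over $\ZZ[1/N]$. So each of its $\Bbbk$-points lifts to the ring of integers in a finite extension of the fraction field of the Witt ring of $\Bbbk$. This gives (i). The map $[U/G]\to M$ is universally closed \cite[Theorem 5.3.1]{Alp14} and $M$ is projective. So (ii) follows from the valuative criterion in \cite[Appendix A]{AHH23}.
\end{proof}

\begin{remark}
The volume of a smooth Fano variety is a positive integer, and for K-semistable ones it is bounded above by Proposition \ref{prop:bir}. So for smooth varieties the primes excluded in Corollary \ref{cor:lift} depend only on the dimension. The results of Section \ref{sec:quant} hold for every $p$. The restriction to large $p$ comes from the use of resolutions and of the minimal model program over $\KK$. Our argument gives no explicit value of $N$, and it leaves open whether Theorem \ref{thm:main} holds at the remaining primes.
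\end{remark}

\end{document}
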